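# Sharp $L^q$ bounds for spectral clusters on manifolds with boundary in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smith and Sogge found the sharp $L^2\to L^q$ bounds for spectral clusters on compact surfaces with boundary, and conjectured the sharp bounds in higher dimensions. We prove their conjecture, including the critical exponent, for Dirichlet and Neumann conditions and every smooth boundary.

## 1. Introduction

Let $M$ be a smooth compact $n$-dimensional Riemannian manifold with boundary. For $\lambda\ge1$, let $\chi_\lambda$ project onto the Dirichlet, or Neumann, eigenfunctions of the Laplacian with frequency in $[\lambda,\lambda+1]$. The Laplacian may be taken with respect to any smooth positive density. Put
$$\delta(q)=n\Big(\frac12-\frac1q\Big)-\frac12,\qquad q_0=\frac{2(n+1)}{n-1},\qquad q_*=\frac{6n+4}{3n-4}.$$

**Known results.** Without boundary, Sogge [So] proved $\|\chi_\lambda\|_{2\to q}\lesssim\lambda^{\delta(q)}$ for $q\ge q_0$. This persists for strictly concave boundaries [G, SS1, A]. In general it fails for $q<q_*$, because of whispering gallery modes [G, SS2].

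Smith and Sogge [SS2] proved it for $q\ge q_*=8$ when $n=2$, for $q\ge5$ when $n=3$, and for $q\ge4$ when $n\ge4$. They conjectured the range $q\ge q_*$ in all dimensions; see also [BSS]. To my knowledge their ranges have not been improved. The results for Lipschitz metrics [KST] give a smaller range. For strictly convex boundaries, the sharp dispersive estimate for waves loses $1/4$ in the decay rate [ILP, ILLP], whereas $q_*$ corresponds to a loss of $1/6$.

**Theorem 1.** *Let $n\ge3$. For either boundary condition,*
$$\|\chi_\lambda\|_{L^2\to L^q}\le C\begin{cases}\lambda^{(\frac23+\frac{n-2}2)(\frac12-\frac1q)},&2\le q\le q_*,\\ \lambda^{\delta(q)},&q_*\le q\le\infty.\end{cases}$$

The second bound is sharp on every $M$, and the first is sharp for the Euclidean ball; see [SS2]. The proof also removes strictness from the concave case, except at the endpoint.

**Theorem 2.** *Let $n\ge2$, and let $\partial M$ be weakly geodesically concave. For either boundary condition, $\|\chi_\lambda\|_{2\to q}\le C_q\lambda^{\delta(q)}$ for all $q>q_0$.*

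**Method.** We suppose that the best constant $B$, over a family of operators closed under parabolic rescaling, is unbounded. A decomposition into tubes shows that short distances contribute only a small multiple of $B$ (§3). We then exclude the glancing points according to their order of contact (§4). Only strictly convex points need a parametrix, and only at distances bounded below (§§5–7).

Reflection across the boundary and the gain at small angles come from [SS2]. Induction by parabolic rescaling is borrowed from Fourier restriction theory, and contradiction by defect measures from the work of Lebeau and Burq. The phases in §5 are those of Melrose and Taylor. Poisson summation over Airy zeros and the role of swallowtails come from [ILP, ILLP]. We use the standard semiclassical calculus [Z], stationary phase and van der Corput's lemma.

## 2. Set-up

We write $\|\cdot\|$ for the $L^2$ norm and the $L^2$ operator norm. The letter $\phi$ denotes a bump function equal to 1 near 0, and $\operatorname{Op}$ denotes left semiclassical quantization.

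Use boundary normal coordinates $X=(x,z)$, where $z=(t,y)\in\mathbb R\times\mathbb R^d$ and $d=n-2$. The dual variables are $\Xi=(\xi,\zeta)$ and $\zeta=(\tau,\eta)$. Put $h=1/\lambda$. Localize a normalized cluster and extend it oddly or evenly in $x$. The result satisfies $\|u\|_{H^2_h}+h^{-1}\|p(X,hD)u\|\lesssim1$, where
$$p=\xi^2+R(|x|,z,\zeta)\tag{2.1}$$
and $R=|\zeta|_g^2-1$. All our symbols have this form, with $R$ real, smooth and polynomial of degree at most two in $\zeta$. Set
$$R_0=R|_{x=0},\qquad G=\{x=\xi=R_0=0\},\qquad \kappa_k=H_{R_0}^k\big(\partial_xR|_{x=0}\big).$$
Weak concavity means $\kappa_0\le0$ on $G$. A *glancing curve* is an integral curve of $H_{R_0}$ in $G$.

Fix $q$, and assume one of the following:

- $n\ge3$ and $q=q_*$;
- $\kappa_0\le0$ on $G$ and $q_0<q\le q_*$.

Write
$$\vartheta=1-\tfrac2q,\qquad |u|_q=h^{\delta(q)}\|u\|_{L^q},\qquad [\![T]\!]=h^{2\delta(q)}\|T\|_{q'\to q}.$$
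Both theorems follow from $|u|_q\lesssim1$, by interpolation with $q=2$ and the known case $q=\infty$ [SS2]. Sobolev's inequality gives
$$|u|_q\lesssim h^{-1/2}\|u\|_{H^1_h}.\tag{2.2}$$
This handles the region where $p$ is elliptic, including large frequencies.

**Lemma 1.** *Let $R$ range over a bounded set in $C^\infty$. Suppose that $p_\Xi\ne0$ on the surfaces $\{p(X,\cdot)=0\}$ and that they have definite second fundamental form, uniformly. If $a\in C_c^\infty$ is supported at distance at least $c$ from $G$, then*
$$|\operatorname{Op}(a)u|_{q_0}\lesssim\|u\|+h^{-1}\|p(X,hD)u\|.$$

*Proof.* Away from $x=0$ this is the estimate of Koch, Tataru and Zworski [KTZ]. Near a characteristic point with $x=0$ and $\xi\ne0$, the symbol $p$ is a nonvanishing multiple of $\xi\mp\sqrt{-R}$. Regard $x$ as time. Apply the Strichartz estimate for this smooth first order evolution [KTZ, §4], with Duhamel's formula, separately on $x\ge0$ and $x\le0$. ∎

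The same estimate covers the interior of $M$. It remains to work near one point of $G$, where we may assume $R_\tau>0$.

### Rescaling

Let $\gamma=(t,y(t),\tau(t),\eta(t))$ be a glancing curve. Given a length $\ell$ and an angle $\alpha$, put
$$x=\alpha\ell x',\qquad t=t_0+c_1\ell t',\qquad y=y(t)+\alpha\ell Ly',\qquad h'=h/(\alpha^2\ell).$$
Let $Uu$ be $e^{-i\varphi/h}u$ in the new variables, where $\varphi=\eta(t)\cdot(y-y(t))+\int_{t_0}^t(\tau+\eta\cdot\dot y)$. The frequencies transform by
$$\xi=\alpha\xi',\quad \eta-\eta(t)=\alpha L^{-T}\eta',\quad \tau-\tau(t)=\dot\eta\cdot(y-y(t))-\dot y\cdot(\eta-\eta(t))+\alpha^2\tau'/c_1.$$
Hamilton's equations cancel the terms of $p$ that are linear in $(y',\eta')$. Choose $c_1$ and the matrix $L$ to normalize the coefficients of $\tau'$ and $\eta'_i\eta'_j$ at the origin. Taylor's formula gives
$$p':=\alpha^{-2}p=\xi'^2+\tau'+|\eta'|^2+k(t')|x'|+O(\ell+\alpha),\qquad k=\frac\ell\alpha\,\kappa_0\circ\gamma.\tag{2.3}$$
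The error bound holds in $C^\infty$ on bounded subsets of $\{x'\ge0\}$. The conjugated operator is $\alpha^2(p'(X',h'D)+O(h'))$.

Let $c_0=(n+1)\vartheta/2-1$, which is positive because $q>q_0$. Fix an integer $N_0\ge3+1/c_0$ and a small $\epsilon_0$. Let $\Omega_r=[-r,r]^{2n}$. A rescaling is *admissible* if
$$\ell,\alpha\le\epsilon_0,\qquad \ell^{N_0}\le\alpha,\qquad |k|\le1\text{ on }[-10,10].$$
Rescale at our glancing point with $(\ell,\alpha)=(\epsilon_0^2,\epsilon_0)$. Let $\mathcal P$ consist of this symbol and all its iterated admissible rescalings centered in $G\cap\Omega_4$.

Each new $\Omega_{10}$ maps into the previous one. A composition of admissible rescalings is an admissible rescaling of the original symbol, with the parameters multiplied. So (2.3) holds uniformly on $\mathcal P$. Moreover $k^{(N)}=O(\ell^{N+1}/\alpha)=O(1)$ for $N\ge N_0$, and lower derivatives are bounded by interpolation. Thus the functions $R$ arising from $\mathcal P$ are bounded in $C^\infty(\Omega_{10})$.

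To $p\in\mathcal P$ attach the bounded self-adjoint operator
$$P=f(hD_x)+\tilde R^w(|x|,z,hD_z).$$
Here $\tilde R$ is $R$ cut off outside $\Omega_9$. The function $f$ is even, equals $\xi^2$ on $[-9,9]$, is at least 81 elsewhere, and is constant near infinity. We still call the symbol $p$. Microlocally in $\Omega_8$ we have $P=P^\circ+O(h)$, where $P^\circ$ is the differential operator with symbol (2.1). Define
$$\|u\|_{(\ell)}=\ell^{-1/2}\|\langle\ell P/h\rangle u\|.$$

Fix $\chi_0\in C_c^\infty(\Omega_2)$ equal to 1 on $\Omega_1$. Let $B(h_0)$ be the best constant in
$$|\operatorname{Op}(\chi_0)u|_q\le B\|u\|_{(1)}\tag{2.4}$$
over $p\in\mathcal P$ and $h_0\le h\le1$. It is finite by (2.2). **It suffices to show that $B(h_0)$ is bounded.**

Suppose not. Then there are $p_j\in\mathcal P$ and $h_j\to0$ such that $B:=B(h_j)\to\infty$ and the best constant for $(p_j,h_j)$ is at least $B/2$. Pass to a subsequence along which $R_j$ converges in $C^\infty$. By making the convergence fast enough, and interpolating with bump functions in $s$, we arrange that
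$$R_j=R(\,\cdot\,;2^{-j})\quad\text{for a family }R(\,\cdot\,;s)\text{ smooth in all variables.}\tag{2.5}$$
We omit $j$, and all limits are taken as $j\to\infty$.

### Commutators

Our symbols are smooth in $\Xi$ and Lipschitz in $X$. Taylor's formula and Schur's test, applied to their kernels, give the product and adjoint rules with error $O(h)$. For smooth $b$ they also give
$$\tfrac ih[P,\operatorname{Op}(b)]=\operatorname{Op}(H_pb)+O(h)\qquad\text{if } b_\xi|_{x=0}=0.\tag{2.6}$$
Indeed, the error due to the corner of $|x|$ carries a factor $b_\xi$, and its kernel is supported in $|x|\le|x-x'|$.

We also use symbols satisfying
$$|\partial_X^\beta\partial_\Xi^{\beta'}b|\lesssim(\alpha\ell)^{-|\beta|}\alpha^{-|\beta'|}.\tag{2.7}$$
For these, products have error $O(\alpha^{-C}h/\ell)$, and
$$\tfrac ih[P,\operatorname{Op}(b)]=\operatorname{Op}(p_\Xi\cdot b_X)+O\big(\alpha^{-C}(1+h\ell^{-2})\big).\tag{2.8}$$

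## 3. Tubes and short distances

In this section cutoffs are supported in a fixed compact subset of the interior of $\Omega_3$. A *tube* with core $(X(t),\Xi(t))$ is a set
$$\{|t-t_0|\le C\ell,\ |X-X(t)|\le C\alpha\ell,\ |\Xi-\Xi(t)|\le C\alpha\}.$$
A symbol is *adapted* to the tube if it is supported there and satisfies (2.7). A core is *straight* if $\Xi(t)=\Xi_0$ and $X(t)$ is the line through $X_0$ in the direction $p_\Xi(X_0,\Xi_0)$, where $p(X_0,\Xi_0)=0$.

**Lemma 2.** *Let $\alpha$ be small, let $h/\ell\le\alpha^{C_1}$ with $C_1$ large, and let $a$ satisfy (2.7). Then $|\operatorname{Op}(a)u|_q\lesssim\alpha^cB\|u\|_{(\ell)}$ for some $c>0$ in each of these cases.*

- **(E)** $|p|\gtrsim\alpha^2$ *on* $\operatorname{supp}a$.
- **(F)** $\alpha\ge\ell^{N_0-1}$, *and $a$ is adapted to a tube around a glancing curve on which $\ell|\kappa_0|\le\alpha$ for $|t-t_0|\le C_1\ell$. Here one may take $c=c_0$.*
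- **(S)** $\ell\le\alpha^2$, *and $a$ is adapted to a straight tube.*

*Proof.* (E) Write $\operatorname{Op}(a)=\operatorname{Op}(a/p)P+O(\alpha^{-C}h/\ell)$. Then (2.2) gives the bound $\alpha^{-C}(h/\ell)^{1/2}\|u\|_{(\ell)}$.

(F) Rescale with parameters $(C_2\ell,C_2\alpha)$, where $1\ll C_2\ll C_1$. This is admissible. The part of the tube where $|p|\le\alpha^2$ maps into $\Omega_{1/2}$. Let $\Gamma=U^{-1}\operatorname{Op}(\chi_0)U$, with a spatial cutoff inserted. Since $h\le h'\le1$, we may apply (2.4) to $Uu$ microlocalized to $\Omega_3$. Scaling back gives
$$|\Gamma u|_q\lesssim(\alpha^2\ell)^{\delta(q)}(\alpha^{n-1}\ell^n)^{-\vartheta/2}B\big(\|u\|+\ell h^{-1}\|Pu\|\big)\lesssim\alpha^{c_0}B\|u\|_{(\ell)}.\tag{3.1}$$
The operator $\operatorname{Op}(a)$ is uniformly bounded on $L^q$, and the proof of (E) applies to $\operatorname{Op}(a)(1-\Gamma)$.

(S) Put $\theta=\max(\alpha,|\xi_0|,|x_0|/\ell)$. If $\theta$ is small, changing $\tau_0$ by $O(\theta^2)$ gives a glancing point over $z_0$. The rescaling there with parameters $(C_2\ell,C_2\theta)$ is admissible. When $\theta\le\alpha^{1/2}$, the proof of (F) gives the constant $\theta^{c_0}B$.

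When $\theta>\alpha^{1/2}$, the rescaled tube stays a fixed distance from $G$, and we use Lemma 1 in place of (2.4). If $\theta$ is not small, the same holds after the dilation $X=X_0+\ell X'$ alone. At the exponent $q_0$ the scaling factor in (3.1) is 1, so $|\Gamma u|_{q_0}\lesssim\|u\|_{(\ell)}$ for the corresponding cutoff $\Gamma$. Young's inequality gives $|\operatorname{Op}(a)w|_q\lesssim\alpha^{n(1/q_0-1/q)}|w|_{q_0}$, which finishes the proof. ∎

**Lemma 3.** *For a fixed cutoff $A=\operatorname{Op}(a)$ and $0<\ell\le1$,*
$$|Au|_q\lesssim B\ell^{-1/2}\|\langle\ell P/h\rangle^{3/4}u\|\le B\|u\|_{(\ell)}.$$

*Proof.* We first bound $|Au|_q$ by $B\|u\|_{(\ell)}$. For $\ell\lesssim h$ use (2.2). Otherwise we may assume $\ell$ small, and we take $\alpha$ to be a small constant. Let $\phi_Q$ be a partition of unity on cubes of side $\ell$. Each $\phi_Qa$ is a sum of $O(1)$ symbols of types (E) and (S). Apply Lemma 2 to $\tilde\phi_Qu$, where $\tilde\phi_Q$ is a wider cutoff; the kernel tails are handled by (2.2). Then sum using $\sum\|\tilde\phi_Qu\|_{(\ell)}^2\lesssim\|u\|_{(\ell)}^2$, which follows from $\|[P,\sum\pm\tilde\phi_Q]\|\lesssim h/\ell$.

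Now apply this bound, with length $2^{-i}\ell$, to the spectral piece of $u$ where $\langle\ell P/h\rangle\approx2^i$, and sum over $i$. ∎

The next lemma sums over tubes with no loss.

**Lemma 4.** *Let $(a_i)$ and $(a_i')$ be two families satisfying (2.7), with $\alpha^2\ell\ge h$, each with boundedly overlapping supports. Suppose that each symbol is supported, for fixed $X$, in a $\Xi$-ball of radius $O(\alpha)$. Suppose also that for all $X,X'$ only $O(1)$ indices have both $a_i(X,\cdot)\ne0$ and $a_i'(X',\cdot)\ne0$. Then*
$$\sum_i\|\operatorname{Op}(a_i)^*g\|_r\|\operatorname{Op}(a_i')^*f\|_r\lesssim\|g\|_r\|f\|_r,\qquad1\le r\le2.$$

*Proof.* For $r=2$, use Cauchy–Schwarz and the Calderón–Vaillancourt theorem for the $\ell^2$-valued symbols. For $r=1$, the norm $\|\operatorname{Op}(a_i)^*g\|_1$ is bounded by a constant times the integral of $|g|$ over $\{X:a_i(X,\cdot)\ne0\}$, so the last hypothesis applies. Interpolate the bilinear map $(g,f)\mapsto(\operatorname{Op}(a_i)^*g\otimes\operatorname{Op}(a_i')^*f)_i\in\ell^1L^r$. ∎

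For $\beta$ in a bounded subset of $C_c^\infty(\{\frac12\le|s|\le2\})$, put
$$T_\ell=\int\beta(s/\ell)e^{-isP/h}\,ds=\ell\,\hat\beta(\ell P/h).$$
By duality,
$$|A_iu|_q\le N_i\|u\|_{(\ell)}\ \ (i=1,2)\quad\Longrightarrow\quad[\![A_1T_\ell A_2^*]\!]\lesssim N_1N_2.\tag{3.2}$$
If $A_1,A_2$ have symbols satisfying (2.7), and $h/\ell\le\alpha^{C_1}$, then
$$[\![A_1T_\ell A_2^*]\!]\lesssim\alpha^{-C}B^2\Big(\frac h\ell+\sup_{\ell/2\le|s|\le2\ell}\|A_1e^{-isP/h}A_2^*\|\Big)^{1/4}.\tag{3.3}$$
To see this, let $W=\langle\ell P/h\rangle$. By (2.8), $\|WA_1T_\ell A_2^*W\|\lesssim\alpha^{-C}\ell$. Interpolate with the unweighted norm to bound $W^{3/4}A_1T_\ell A_2^*W^{3/4}$, and apply Lemma 3 on both sides.

**Proposition 5.** *For a fixed cutoff $A=\operatorname{Op}(a)$ and $h\le\ell\le1$,*
$$[\![AT_\ell A^*]\!]\lesssim(\ell+h/\ell)^cB^2.$$

*Proof.* By Lemma 3 and (3.2), we may assume that $\epsilon=\ell+h/\ell$ is small. Let $\alpha$ be a small positive power of $\epsilon$. Let $\phi_Q$ be a partition of unity on cubes of side $\ell/100$.

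Since $\operatorname{ad}_X^kP=O(h^k)$, we have $\operatorname{ad}_X^ke^{-isP/h}=O(\ell^k)$ for $|s|\le2\ell$. The operators $(\ell P/h)^iT_\ell$ have the same form as $T_\ell$. Leibniz's rule and Lemma 3 therefore give $[\![\operatorname{ad}_X^k(AT_\ell A^*)]\!]\lesssim\ell^kB^2$, and hence
$$[\![\phi_QAT_\ell A^*\phi_{Q'}]\!]\lesssim_k B^2\langle\operatorname{dist}(Q,Q')/\ell\rangle^{-k}.$$
By a geometric mean and Schur's test, it suffices to gain a power of $\epsilon$ for each pair $Q,Q'$.

Choose a maximal family of straight cores over $Q$ that are $(\alpha\ell,\alpha)$-separated at one fixed time. Their tubes have bounded overlap and cover $\{|p|\le\alpha\}$ over $Q$. Thus $\phi_Qa$ is a sum of $O(\alpha^{-C})$ adapted symbols $a_i$ and one symbol of type (E). Decompose $\phi_{Q'}a$ likewise, with adapted symbols $a'_k$, and write $A_i,A'_k$ for the operators. Terms containing a symbol of type (E) are handled by (3.2).

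Let $v(\Xi)=p_\Xi(X_{Q'},\Xi)$, where $X_{Q'}$ is the center of $Q'$, and let $b_s=a_k'(X-sv(\Xi),\Xi)$. By (2.8) and Duhamel's formula,
$$e^{-isP/h}\operatorname{Op}(b_0)^*=\operatorname{Op}(b_s)^*e^{-isP/h}+O(\alpha^{-C}\epsilon),\qquad|s|\le2\ell.$$
Call $(i,k)$ *linked* if $\operatorname{supp}a_i$ meets $\operatorname{supp}b_s$ for some $\ell/2\le|s|\le2\ell$. By (3.3), the unlinked pairs contribute $O(\alpha^{-C}\epsilon^{1/4}B^2)$ in total.

Each index is linked to $O(1)$ others, and linked pairs occur only if $Q$ and $Q'$ are separated in $t$ by about $\ell$. Two points $X\in Q$ and $X'\in Q'$ then determine the direction of a linked core to within $O(\alpha)$. By (2.3) they also determine its frequency to within $O(\alpha)$. So Lemma 4 applies to the linked pairs. Insert slightly wider adapted cutoffs and use (S) and (3.2). Up to $O((h/\ell)^\infty)$ errors,
$$h^{2\delta(q)}\sum_{\rm linked}|\langle T_\ell A_k'^*f,A_i^*g\rangle|\lesssim\alpha^{2c}B^2\sum_{\rm linked}\|A_k'^*f\|_{q'}\|A_i^*g\|_{q'}\lesssim\alpha^{2c}B^2\|f\|_{q'}\|g\|_{q'}.\quad∎$$

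Let $N_\epsilon(A)$ be the best constant in $|Au|_q\le N_\epsilon(A)\|u\|_{(\epsilon)}$. Then
$$N_\epsilon(A)^2=[\![A\,\epsilon\langle\epsilon P/h\rangle^{-2}A^*]\!],\qquad \epsilon\langle\epsilon P/h\rangle^{-2}=\tfrac12\int e^{-|s|/\epsilon}e^{-isP/h}ds.$$
Decompose the integral dyadically. For each fixed $L$, the part $|s|\lesssim Lh$ contributes $O_L(1)=o(B^2)$ by (2.2). Proposition 5 makes the other terms summable. Letting $L\to\infty$ after $j\to\infty$ gives
$$\limsup\frac{N_\epsilon(A)^2}{B^2}\lesssim e^{-c/\epsilon}+\sum_{\text{dyadic }\ell\le1}e^{-c\ell/\epsilon}\limsup\sup_\beta\frac{[\![AT_\ell A^*]\!]}{B^2}\lesssim\epsilon^{c}.\tag{3.4}$$

## 4. Excluding the glancing points

From now on, $G$, $\kappa_k$ and the symbols integrated against defect measures refer to the limit of $p_j$.

Call a point in the interior of $\Omega_3$ *good* if $N_1(\operatorname{Op}(a))=o(B)$ for some fixed $a$ equal to 1 near it. Let $Z$ be the relatively closed set of other points. By a partition of unity, every fixed cutoff supported off $Z$ has $N_1=o(B)$. Lemma 1 and Bernstein's inequality give $Z\subset G$.

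To show that $\rho$ is good, take $a$ supported near $\rho$ and any sequence $u=\operatorname{Op}(a)u_0$ with $\|u_0\|_{(1)}\le1$. We must show that
$$\mathcal N(u):=\limsup|u|_q/B$$
vanishes. Passing to a subsequence, we may assume that $u$ has a semiclassical defect measure $\mu$. It is supported in $\{p=0\}$, and (2.6) gives
$$\Big|\int H_pb\,d\mu\Big|\lesssim\sup|b|\qquad\text{if }b_\xi|_{x=0}=0.\tag{4.1}$$

**Criterion.** *Suppose that for every small $\epsilon$ there is a smooth $0\le b_\epsilon(x,z,\zeta)\le1$, equal to 1 near $Z\cap\operatorname{supp}a$, such that $|H_pb_\epsilon|\lesssim1/\epsilon$ on $\operatorname{supp}\mu$ and $\mu(\operatorname{supp}b_\epsilon)\lesssim\epsilon$. Then $\mathcal N(u)=0$.*

Indeed, (2.6) gives
$$\limsup\|\operatorname{Op}(b_\epsilon)u\|_{(\epsilon)}^2\lesssim\epsilon+\int\big(\epsilon^{-1}b_\epsilon^2+\epsilon|H_pb_\epsilon|^2\big)d\mu\lesssim1.$$
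By (3.4), $\mathcal N(u)=\mathcal N(\operatorname{Op}(b_\epsilon)u)\lesssim\epsilon^{c/2}$.

**Proposition 6.** *If $n\ge3$ and $q=q_*$, then points of $G$ with $\kappa_0>0$ are good.*

This is proved in §§5–7. There are no such points in the setting of Theorem 2. We now finish the proof assuming Proposition 6.

### Step 1: points with $\kappa_0<0$ are good

Take $b_\epsilon=\phi(x/\epsilon^2)\phi(R_0/\epsilon^2)$. On $\operatorname{supp}b_\epsilon\cap\{p=0\}$ we have $|\xi|\lesssim\epsilon$ and $H_pR_0=O(x)$. Hence $|H_pb_\epsilon|\lesssim1/\epsilon$ there.

Apply (4.1) to $b=\tanh(x/r)\tanh(\xi/\epsilon)$. Both terms of $H_pb$ are nonnegative on $\operatorname{supp}\mu$, since $R_x\le-c$ there. Letting $r\to0$ gives
$$\mu\{x=0,\ \xi\ne0\}=0,\qquad\mu\{x\ne0,\ |\xi|\le C\epsilon\}\lesssim\epsilon.$$
To apply the criterion, it remains to show that $\mu(G)=0$.

Let $F=\tanh(x/r)$ with $r=C_3h^{2/3}$, and consider the Morawetz multiplier $\mathcal M=FhD_x+hD_xF$. For $w=\operatorname{Op}(b_\epsilon)u$, Gårding's inequality in $z$ gives
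$$\big\langle\tfrac ih[P,\mathcal M]w,w\big\rangle\ge\int\Big(4F'|hD_xw|^2-h^2F'''|w|^2+c|F||w|^2\Big)-o(1).$$
Since $F'''\le6r^{-3}|F|$, the middle term is absorbed when $C_3$ is large. Poincaré's inequality on $|x|\le2r$ bounds the remaining terms below by $c'\|w\|^2$. Hence $\|w\|^2\lesssim\|w\|_{(1)}\|hD_xw\|+o(1)$. As $H_pb_\epsilon=0$ on $G$, it follows that
$$\mu(G)\lesssim\big(1+\epsilon^{-1}\mu(\operatorname{supp}b_\epsilon\setminus G)^{1/2}\big)\,\epsilon,$$
which tends to 0 with $\epsilon$.

### Step 2: points of finite order are good

We now know that $\kappa_0=0$ on $Z$. Suppose that $\kappa_{k-1}=0$ on $Z$, and let $\rho\in Z$ have $\kappa_k(\rho)\ne0$. Near $\rho$, the function $H_p\kappa_{k-1}=\kappa_k+O(x)$ has a fixed sign and is bounded away from zero. Applying (4.1) to $\tanh(\kappa_{k-1}/\epsilon)$ gives $\mu\{|\kappa_{k-1}|\le C\epsilon\}\lesssim\epsilon$. The criterion, with $b_\epsilon=\phi(\kappa_{k-1}/\epsilon)$, shows that $\rho$ is good, which is a contradiction.

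By induction, every $\kappa_k$ vanishes on $Z$. For $\rho\in Z\cap\Omega_2$, let $\gamma_\rho(s)=\exp(sH_{R_0})\rho$. Then, uniformly in $\rho$,
$$(|\kappa_0|+|\kappa_1|)(\gamma_\rho(s))=O(|s|^\infty).\tag{4.2}$$

### Step 3: points of infinite order

Fix a small $\ell$ and put $\alpha=\ell^{N_0-1}$. We claim that, for $A=\operatorname{Op}(\chi_0)$,
$$\limsup[\![AT_\ell A^*]\!]/B^2\lesssim\alpha^{2c_0}\le\ell^2.\tag{4.3}$$

First we prove a propagation statement. Let $\rho\in Z\cap\Omega_2$, let $r=c\alpha\ell$ with $c$ small, and set
$$\Delta_s=r^{-2}\big(x^2+|(z,\zeta)-\gamma_\rho(s)|^2\big)+r^{-4}R_0^2.$$
Consider the set $\{\Delta_s\le2,\ |p|\le r^2\}$ for $|s|\le2\ell$. By (4.2), $|\kappa_0|+|\kappa_1|\lesssim r$ there. Consequently $R-R_0=O(r^2)$, $\xi=O(r)$ and $H_pR_0=O(r^2)$. It follows that $|(\partial_s+H_p)\Delta_s|\le C_4$ on this set, with $C_4$ independent of $\ell$.

Let $g_s=\phi_1(\Delta_s-C_4s)$, where $\phi_1$ is nonincreasing, equals 1 on $(-\infty,\frac12]$ and vanishes on $[1,\infty)$. Then, for $0\le s\le2\ell$,
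$$(\partial_s+H_p)g_s\ge-C(p/r^2)^{2k}\quad\text{for every }k,$$
with $C$ independent of $k$. Let $w(0)$ be bounded in $L^2$ and microlocalized in $\{\Delta_0<\frac12,\ |p|<r^2/2\}$, and let $w(s)=e^{-isP/h}w(0)$. The norms $\|P^kw(s)\|$ are conserved. So (2.6) and Gårding's inequality give
$$\tfrac d{ds}\operatorname{Re}\langle\operatorname{Op}(g_s)w,w\rangle\ge-C4^{-k}-o(1).$$
Let $k\to\infty$. We conclude that $w(s)$ is microlocalized within distance $\alpha\ell$ of $\gamma_\rho(s)$, up to $o(1)$ in $L^2$. Negative $s$ is treated in the same way.

Now repeat the proof of Proposition 5, using as cores a maximal separated family of curves $\gamma_\rho$ with $\rho\in Z\cap\Omega_2$. The tubes cover a neighborhood of $Z\cap\Omega_2$, so the remaining symbols contribute $o(B^2)$. Call $(i,k)$ linked if $\gamma_\rho(s)$ comes within $2\alpha\ell$ of $\operatorname{supp}a_i$ for some $\rho\in Z\cap\operatorname{supp}a_k'$ and some $\ell/2\le|s|\le2\ell$.

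For an unlinked pair, split $a_k'$ into finitely many pieces, each supported either off $Z$ or very near a point of $Z$. The propagation statement and (3.3) show that the pair contributes $o(B^2)$.

For times $O(\ell)$ the glancing flow is bi-Lipschitz in the metric $|y|/\ell+|\eta|$. For times comparable to $\ell$, the matrix $\partial y/\partial\eta$ is invertible with inverse $O(1/\ell)$, by (2.3). So Lemma 4 again applies to the linked pairs. By (4.2), for large $j$ each tube lies in a tube of type (F) for $p_j$. This proves (4.3).

Inserting (4.3) in (3.4) gives $\limsup N_\epsilon(A)/B\lesssim\epsilon$. But $B/2\le N_1(A)\le\epsilon^{-1/2}N_\epsilon(A)$, which is impossible for small $\epsilon$. This proves Theorem 2, and reduces Theorem 1 to Proposition 6.

## 5. Strictly convex points

From now on $q=q_*$ and $n\ge3$. Thus
$$q<6,\qquad 2\delta(q)=\vartheta\Big(\frac d2+\frac23\Big),\qquad\frac{1-\vartheta}\vartheta=\frac{3n-4}6\ge\frac56.\tag{5.1}$$
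Let $\rho=(X_0;0,\zeta_0)\in G$ have $\kappa_0(\rho)>0$. We work on a small fixed patch around $\rho$. The letter $\eta$ now denotes a parameter, and $\omega=(E,\eta)\in\mathbb R\times\mathbb R^d$.

### Phases

**Lemma 7.** *Near $(X_0,0)$ there are real functions $\psi(X,\omega)$ and $m(X,\omega)\ge c>0$, converging in $C^\infty$ as $j\to\infty$, with the following properties. At $x=0$ we have $\psi_x=0$ and $|\det\psi_{z\omega}|\ge c$, and $\psi_z(X_0,0)\to\zeta_0$. With $\tilde x=xm$, for $x\ge0$,*
$$p(X,\psi_X+\sigma\tilde x_X)=b\,(\sigma^2+\tilde x-E)+r_0+r_1\sigma.\tag{5.2}$$
*Here $b,r_0,r_1$ are smooth functions of $(X,\omega)$, and $b=m^2$ at $x=0$. All derivatives of $r_0,r_1$ are $O((\tilde x-E)_+^\infty)$.*

*Proof.* This is the Melrose–Taylor construction, which we recall to obtain uniformity. First fix $R$, and use the smooth extension of $p$ from $x\ge0$.

Melrose's theorem on glancing hypersurfaces ([M], [H, §21.4]) gives local symplectic coordinates $(\hat x,\hat t,\hat y;\sigma,-E,\eta)$ in which $\{x=0\}=\{\hat x=0\}$ and $\Sigma:=\{p=0\}=\{\sigma^2+\hat x=E\}$. Convexity gives $\hat x/x>0$. These coordinates induce coordinates on the cotangent bundle of the boundary. Since $H_{R_0}$ is not vertical, a linear symplectic change of $(\hat y,\eta)$ makes $(z,\omega)$ coordinates there. The projection $\Sigma\to(X,\omega)$ is then a fold, with kernel $\partial_\xi$ at $\rho$.

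Take a smooth primitive of $\Xi\,dX$ on the Lagrangian leaves $\Sigma\cap\{\omega=\text{const}\}$. In a fold coordinate $\varsigma$, with $x=x_c(z,\omega)-\varsigma^2$, its $\varsigma$-derivative is $-2\varsigma\xi$. Since $\partial_\varsigma\xi\ne0$, its odd part vanishes to exactly third order. By Whitney's theorem on even functions, the primitive is $\psi\mp\frac23\Upsilon^{3/2}$, where $\psi,\Upsilon$ are smooth in $(X,\omega)$ and $\Upsilon_x<0$.

At $x=0$, Stokes' theorem shows that the two values of the primitive differ by the area $\frac43E^{3/2}$ of $\{0\le\hat x\le E-\sigma^2\}$. Hence $\Upsilon=E$ for $x=0$, $E\ge0$. The two values of $\xi$ are opposite, so also $\psi_x=0$ there. Put $\tilde x=\Upsilon|_{x=0}-\Upsilon$, and replace $\psi$ by $\psi-x\,\psi_x|_{x=0}$. The left side of (5.2) is quadratic in $\sigma$, and it vanishes when $x\ge0$ and $\sigma^2=E-\tilde x$. This proves (5.2).

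For uniformity, apply the construction to the family (2.5), treating $s$ as one more component of $z$. This introduces one extra component of $\eta$. Differentiating (5.2) gives $R_\zeta\cdot\psi_{zE}=-m^2\ne0$ at the base point. We can therefore set one component of $\eta$ equal to zero and keep $\det\psi_{z\omega}\ne0$ in the original variables $z$. ∎

At $x=E=0$, the identity (5.2) also shows that $R_\zeta\cdot\psi_{z\eta}=0$ and that $R_\zeta\cdot\psi_{z\eta\eta}$ is definite. Put $\Phi=\psi(0,z,\omega)-\psi(0,z',\omega)$, and distinguish whether $z-z'$ is nearly parallel to $R_\zeta$. For each $z\neq z'$, one of the following holds throughout a small enough $\omega$-patch:
$$|\Phi_\eta|\gtrsim|z-z'|,\qquad\text{or}\qquad\pm\Phi_{\eta\eta}\gtrsim|z-z'|\,I\ \text{ and }\ |\Phi_E|\approx|z-z'|.\tag{5.3}$$

### Conjugation to the Airy operator

The operator $P$ commutes with reflection. So we may take $u$ odd or even, and work on $x>0$ with the Dirichlet or Neumann condition. Let $H=h^2D^2+\tilde x$ on $\tilde x>0$, with the same condition. Its normalized eigenfunctions $e_k$ are multiples of $\operatorname{Ai}(h^{-2/3}(\tilde x-E_k))$.

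For small $\varepsilon>0$, define the following operators on functions $v(\tilde x,\omega)$:
$$\Pi=1_{H\le\varepsilon}1_{|E|\le\varepsilon},\qquad\mathcal D=\frac{H-E}h,\qquad \mathcal S_av=(2\pi h)^{-\frac{n-1}2}\int e^{i\psi/h}a(X,\omega)\,v(\tilde x(X,\omega),\omega)\,d\omega.$$
If $a$ is independent of $x$ near $x=0$, then $\mathcal S_a$ preserves the boundary condition.

Pass unitarily to the variables $\log x$ and $\log\tilde x$. Then $\mathcal S_a$ is a Fourier integral operator with amplitude $am^{-1/2}$ and phase
$$\psi+\varsigma(\log x+\log m-\log\tilde x).\tag{5.4}$$
This phase is uniformly nondegenerate for small $\varsigma$. Let $\mathcal F_a$ be the operator cut off to small $\varsigma$ and bounded $|\log(x/\tilde x)|$. It is bounded on $L^2$.

Modulo $O(h^\infty)$, functions $w\in\operatorname{Ran}\Pi$ are supported in $\tilde x\le2\varepsilon$ and are restrictions of functions with bounded frequency. By nonstationary phase their logarithmic frequency $\varsigma$ is $O(\varepsilon)$. Hence $\mathcal S_a\Pi=\mathcal F_a\Pi+O(h^\infty)$, and similarly, for smooth $g(\tilde x,\omega)$,
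$$\|\mathcal S_a(g\,(hD)^iw)\|\lesssim\|g\,(hD)^iw\|+O(h^\infty)\|w\|.\tag{5.5}$$
This also holds if each derivative of $a$ costs $h^{-1/3}$.

Let $g=(\tilde x-E)_+$. Pairing $(H-E)w$ with $g^2w$ and integrating by parts gives
$$\|g\,hDw\|+\|g^{3/2}w\|\lesssim\|g^{1/2}(H-E)w\|+h\|w\|\lesssim h\big(\varepsilon^{1/2}\|\mathcal Dw\|+\|w\|\big).$$
Regard $r_0,r_1$ as functions of $(\tilde x,z,\omega)$ and expand them in Fourier series in $z$. Then (5.2) and (5.5) give
$$\|h^{-1}P^\circ\mathcal S_aw-\mathcal S_{ab}\mathcal Dw\|\lesssim\|w\|+\varepsilon^{1/2}\|\mathcal Dw\|,\qquad w\in\operatorname{Ran}\Pi.\tag{5.6}$$
For small $h$, the constants are independent of $\varepsilon$.

### Representing $u$

Let $u$ be as in §4. On $\{p=0\}$ near $\rho$, convexity gives $|H_pR_0|\lesssim|x|\lesssim|R_0|$. Replacing $u$ by $\operatorname{Op}(\phi(R_0/r))u$ therefore keeps $\limsup\|u\|_{(1)}$ bounded uniformly in $r$. It does not change $\mathcal N(u)$, since $Z\subset G$. Letting $r\to0$ slowly with $j$, we may assume that $\mu$ is supported in $G$. Thus $xu$, $hD_xu$ and $\operatorname{Op}(R_0)u$ tend to zero in $L^2$.

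We have $\sup_x\|u(x,\cdot)\|^2\le2h^{-1}\|u\|\|hD_xu\|$. So cutting $u$ off from $x\le Lh$, with $L\to\infty$ slowly, gives $u^\flat$ such that
$$\|u-u^\flat\|+\|hD_xu^\flat\|+\|hx^{-1}u^\flat\|\to0.$$

Take $a=1$ near $(X_0,0)$, and put $v_0=\mathcal F_{ab}^*u^\flat$. Powers of $x$ pass through $\mathcal F_{ab}^*$ as powers of $\tilde x$, changing only the amplitude. Applying $x\partial_x$ to (5.4) gives $\varsigma(1+O(x))+O(x^2)$. One integration by parts thus yields
$$\|hDv_0\|+\|h\tilde x^{-1}v_0\|+\|\tilde xv_0\|\lesssim\|hD_xu^\flat\|+\|hx^{-1}u^\flat\|+\|xu^\flat\|\to0.$$
So $v_0$ is in the form domain of $H$ and $\langle Hv_0,v_0\rangle\to0$. Also $Ev_0\to0$, because $E=O(|R_0|+x+|\varsigma|)$ on the canonical relation. Hence $\Pi v_0-v_0\to0$.

Choose $a'$, independent of $x$ near $x=0$, so that the pseudodifferential operator $\mathcal F_{a'}\mathcal F_{ab}^*$ has principal symbol 1 at $x=\varsigma=0$ near $\rho$. Then $v=(\mathcal S_{ab}\Pi)^*u$ satisfies $\|u-\mathcal S_{a'}v\|\to0$. By Green's formula and (5.6),
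$$|\langle v,\mathcal Dw\rangle|\lesssim\|w\|+\varepsilon^{1/2}\|\mathcal Dw\|,\qquad w\in\operatorname{Ran}\Pi.$$
Put $v_1=1_{|\mathcal D|\le\varepsilon^{-1/2}}v$. Testing with $w=\mathcal Dv_1$ and with $w=\mathcal D^{-1}(v-v_1)$ gives
$$\|\mathcal Dv_1\|\lesssim1,\qquad\|v-v_1\|\lesssim\varepsilon^{1/2}.\tag{5.7}$$

We use the classical Airy asymptotics. They show that $E_k$ extends to a smooth function of $k$, with $E_k\sim(3\pi hk/2)^{2/3}$ and corresponding asymptotics for all derivatives. For $k\approx K=\theta^3/h$ they also give
$$e_k(\tilde x)=c_{k,K}(h\theta)^{-1/2}\int e^{i(\sigma^3/3+\sigma(\tilde x-E_k))/h}d\sigma,\qquad c_{k,K}\approx1.\tag{5.8}$$
With $\beta\ge0$ generating a dyadic partition of unity, define
$$W(E_k)=1_{E_k\le Ch^{1/3}}+\sum_{h^{-1/2}\le K\le\varepsilon^{3/2}/h}c_{k,K}^{-2}\,\beta(k/K),\qquad \mathcal E=\mathcal S_{a'}W(H)^{1/2}\langle\mathcal D\rangle^{-1}1_{|\mathcal D|\le\varepsilon^{-1/2}},$$
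where $K$ is dyadic. Since $W(E_k)\approx1$ for $E_k\le\varepsilon$, we have $\mathcal S_{a'}v_1=\mathcal Ef$ with $\|f\|\lesssim1$.

For any $f$, extend $\mathcal Ef$ by parity. By (5.6), with $C\varepsilon$ in place of $\varepsilon$, we have $\|P^\circ\mathcal Ef\|\lesssim h\|f\|$. By ellipticity in $\xi$, the function $\mathcal Ef$ is microlocalized near $\rho$ up to $O(h)$ in $H^2_h$. Hence $\|\mathcal Ef\|_{(1)}\lesssim\|f\|$. Lemma 3 with length $\varepsilon^{1/2}$, together with (5.7), now gives
$$\mathcal N(u)\lesssim\varepsilon^{1/4}+\limsup[\![\mathcal E\mathcal E^*]\!]^{1/2}/B.$$

Let $\phi_I(t)$ be a partition of unity on intervals of a small fixed length $\ell$. For any bounded sequence $f$, apply (4.1) to a defect measure of $\mathcal Ef$, with $b=\tanh((t-t_I)/\ell)$. This gives $\limsup\|\phi_I\mathcal Ef\|_{(\ell)}\lesssim1$. By (3.4), the sum of $\phi_I\mathcal E\mathcal E^*\phi_{I'}$ over $\operatorname{dist}(I,I')\le10\ell$ has $[\![\cdot]\!]\le(C\ell^c+o(1))B^2$, with $C$ independent of $\varepsilon$.

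We shall prove that, if $\varepsilon$ is small depending on $\ell$, then
$$[\![\phi_I\mathcal E\mathcal E^*\phi_{I'}]\!]\le C_{\ell,\varepsilon}\qquad\text{for }\operatorname{dist}(I,I')>10\ell.\tag{5.9}$$
This gives $\mathcal N(u)\lesssim\varepsilon^{1/4}+\ell^{c/2}$, and Proposition 6 follows.

The operator $\mathcal E\mathcal E^*$ is linear in $W$, so we treat the two terms of $W$ separately. From now on constants may depend on $\ell$ and $\varepsilon$. Kernels are restricted to fixed neighborhoods of $I\times I'$, so that $|z-z'|\approx1$.

## 6. Low modes

Put $\alpha=h^{1/3}$ and take $W=1_{H\le C\alpha}$. Modulo $O(h^\infty)$ we may cut the amplitude off to $x,|E|\lesssim\alpha$. Take a partition $\sum\beta_\nu(\eta)^2=1$ on balls of radius $\alpha$ with centers $\eta_\nu$. Define
$$\mathcal E_{\nu l}=\mathcal E\,\beta_\nu\,1_{[l,l+1)}(h^{-1/2}H),\qquad T_\nu=\sum_l\mathcal E_{\nu l}\mathcal E_{\nu l}^*,$$
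so that $\mathcal E\mathcal E^*=\sum_\nu T_\nu$.

An operator has *type $(\nu,l)$* if it is a sum of $O(1)$ terms $\mathcal S_a(\alpha^{-1/2}hD)^ig(H,\mathcal D)$ of the following kind.

- The amplitude $a$ is bounded, smooth at scale $\alpha$, and supported in $x,|E|,|\eta-\eta_\nu|\lesssim\alpha$.
- The function $g$ is bounded and supported in $\{l\le h^{-1/2}H<l+1,\ |\mathcal D|\le\varepsilon^{-1/2}\}$.

The Airy equation gives $\|(hD)^iw\|\lesssim\alpha^{i/2}\|w\|$ on $\operatorname{Ran}1_{H\le C\alpha}$. So these operators are bounded on $L^2$, by (5.5).

**Tangential dispersion.** If $\mathcal E',\mathcal E''$ have type $(\nu,l)$, then
$$\|\mathcal E'\mathcal E''^*\|_{L^{q'}_zL^2_x\to L^q_zL^2_x}\lesssim h^{-\vartheta d/2}.\tag{6.1}$$

To prove this, let $\pi_k$ project onto $e_k$. The operator-valued kernel at $(z,z')$ is an integral, over bounded $\upsilon$, of terms
$$h^{-d}\int\sum_kg_k\,e^{i\Phi(\omega_k)/h}\,U'(z,\omega_k)\,\pi_k\,U''(z',\omega_k)^*\,d\eta,\qquad\omega_k=(E_k-h\upsilon,\eta).$$
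Here $g_k$ is bounded and supported in the $l$-th block, and $U',U''$ have the form
$$U(z,\omega)w=e^{i(\psi(X,\omega)-\psi(0,z,\omega))/h}\,a\cdot\big((\alpha^{-1/2}hD)^iw\big)(\tilde x).$$
An $\omega$-derivative of $U$ costs $x^2/h$, $\alpha^{-1}$ or $xD$. Each of these is $O(h^{-1/2})$ on $\operatorname{Ran}1_{H\le C\alpha}$.

The values $E_k$ in the block lie in an interval of length $h^{1/2}$. The fundamental theorem of calculus in $E$ therefore gives $\|\sum_kU(z,\omega_k)\pi_k\|\lesssim1$, and the same for $(h^{1/2}\partial_\eta)^\beta U$. Integrate by parts with $(1+|\Phi_\eta|^2/h)^{-1}(1+\Phi_\eta\cdot D_\eta)$. By (5.3), the kernel has norm at most
$$C_Nh^{-d}\int\big\langle h^{-1/2}\Phi_\eta(lh^{1/2},\eta)\big\rangle^{-N}d\eta\lesssim h^{-d/2},\tag{6.2}$$
where the integral is over $|\eta-\eta_\nu|\lesssim\alpha$. Interpolation with the $L^2$ bound proves (6.1).

**The normal variable.** There are operators $\mathcal E^{(i)}_l$, $0\le i\le3$, of type $(\nu,l)$ such that
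$$\Big\|\sum_l\mathcal E_{\nu l}f_l\Big\|_{L^q}\lesssim\alpha^{-\vartheta}\Big(\sum_{l,i}\|\mathcal E_l^{(i)}f_l\|^2_{L^q_zL^2_x}\Big)^{1/2}.\tag{6.3}$$
This estimate is local in $z$ at scale $\alpha$.

To prove it, let $\psi_\nu(z)$ and $m_\nu(z)$ be $\psi$ and $m$ at $x=0$, $\omega=(0,\eta_\nu)$. Let $V$ and $\kappa$ be $R_\zeta$ and $R_x$ at $(0,z,\nabla\psi_\nu)$. Put
$$\mathcal V=V\cdot(hD_z-\nabla\psi_\nu),\qquad \mathcal L=\alpha^{-2}(\mathcal V+h^2D_x^2+\kappa x),\qquad \mathcal M_l=h^{-1/2}\mathcal V+m_\nu^2l.$$
The symbol of $\alpha^2\mathcal L$ differs from $p$ by $O(x^2+|\zeta-\nabla\psi_\nu|^2)$. Also, by (5.2),
$$V\cdot(\psi_z+\sigma\tilde x_z-\nabla\psi_\nu)=-m_\nu^2E+O(\alpha^2)+O(x)\sigma.$$
Since $\alpha^{3/2}=h^{1/2}$, applying $1$, $\mathcal M_l$, $\mathcal L$ or $\mathcal M_l\mathcal L$ to $\mathcal E_{\nu l}$ gives an operator of type $(\nu,l)$. These are the $\mathcal E_l^{(i)}$.

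Remove the factor $e^{i\psi_\nu/h}$ and restrict to an integral curve of $V$, with parameter $s$. Then $\mathcal V=hD_s$. On an interval $J$ of length $\alpha$, freezing $\kappa$ and $m_\nu$ changes $\mathcal L$ and $\mathcal M_l$ by bounded functions. In the variables $s/\alpha$ and $x/\alpha^2$, after reflection, $\mathcal L$ becomes $D_s+D_x^2+\kappa|x|$.

This operator satisfies the local $L^q_{s,x}$ Strichartz estimates for $2\le q\le6$. Indeed $|x|=\langle x\rangle+O(1)$, and the short time dispersive estimate holds for smooth potentials whose derivatives of order at least two are bounded [F]. Scaling back, $w=\sum_l\mathcal E_{\nu l}f_l$ satisfies
$$\|w\|_{L^q(J\times\mathbb R_+)}\lesssim\alpha^{-3\vartheta/2}\big(\|w\|_{L^2(J\times\mathbb R_+)}+\|\mathcal Lw\|_{L^2(J\times\mathbb R_+)}\big).$$
Plancherel's theorem in $s$ and Cauchy–Schwarz in $l$ give, for any functions $w_l$,
$$\Big\|\sum w_l\Big\|^2_{L^2(J\times\mathbb R_+)}\lesssim\sum\big(\|w_l\|^2_{L^2(2J\times\mathbb R_+)}+\|\mathcal M_lw_l\|^2_{L^2(2J\times\mathbb R_+)}\big).$$
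Hölder's inequality in $s$ gains a factor $\alpha^{\vartheta/2}$. Summing $q$-th powers over intervals and curves, and using Minkowski's inequality, gives (6.3).

Now apply (6.3) to the left factor of $T_\nu$, its dual to the right factor, and (6.1) in between. By (5.1),
$$\|T_\nu\|_{q'\to q}\lesssim\alpha^{-2\vartheta}h^{-\vartheta d/2}=h^{-2\delta(q)}.\tag{6.4}$$

**Summation in $\nu$.** Put $Y_\nu(z)=\psi_\eta(0,z,0,\eta_\nu)$. By (6.2), the kernel of $T_\nu$ is $O(h^\infty)$ unless $|Y_\nu(z)-Y_\nu(z')|\lesssim\alpha$. A $z$-derivative of $U$ costs at most $h^{-1/2}$, so $T_\nu$ is microlocalized on both sides to $|\zeta-\nabla\psi_\nu|\lesssim\alpha$. Hence
$$\phi_IT_\nu\phi_{I'}=\sum_{Y\in\alpha\mathbb Z^d}A_{\nu Y}T_\nu A_{\nu Y}'^*+O(h^\infty).$$
Here $A_{\nu Y}$ and $A'_{\nu Y}$ are tangential operators whose symbols, over $I$ and $I'$ respectively, are adapted to $\{|Y_\nu(z)-Y|+|\zeta-\nabla\psi_\nu|\lesssim\alpha\}$.

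These sets have bounded overlap. By (5.3), a pair $z,z'$ lies under only $O(1)$ of them. Lemma 4 holds in the variable $z$, with $x$ as a parameter, by the same proof. Together with (6.4), it gives (5.9) for the low modes.

## 7. High modes

Consider one dyadic term of $W$. Write $K=\theta^3/h$, where $h^{1/6}\le\theta\le\varepsilon^{1/2}$. We may fix the value $\upsilon$ of $\mathcal D$, so that $E=E_k-h\upsilon$, and integrate over the bounded range of $\upsilon$ at the end.

Suppose that an operator $T$ has $L^2$ norm $O(N_2)$, with $N_2\lesssim1$, and kernel $O(h^{-(n-1)/2}N_\infty)$. Interpolation and (5.1) give
$$[\![T]\!]\lesssim\big(h^{1/6}N_\infty N_2^{5/6}\big)^\vartheta.\tag{7.1}$$

Insert (5.8). Modulo $O(h^\infty)$, we may cut off to $|\sigma|\lesssim\theta$ and $x\lesssim\theta^2$. Poisson summation in $k$ writes our operator as $\sum_NT_N$, where
$$T_N(X,X')=h^{-n}\int e^{i(\varphi(X,\omega,\sigma)-\varphi(X',\omega,\sigma'))/h-2\pi iNk(E)}\,\mathfrak a\;d\omega\,d\sigma\,d\sigma',$$
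$$\varphi=\psi+\sigma(\tilde x-E)+\sigma^3/3.$$
The amplitude $\mathfrak a$ is $a'(X,\omega)\overline{a'(X',\omega)}$ times a product of smooth cutoffs in the separate variables
$$s=\sigma/\theta,\quad s'=\sigma'/\theta,\quad\bar x=x/\theta^2,\quad\bar x'=x'/\theta^2,\quad e=E/\theta^2\approx1.$$
Integration by parts in $E$ removes the terms with $|N|\ge C/\theta$.

Decompose dyadically into $|s|\approx r$ and $|s'|\approx r'$. The smallest piece is $|s|\lesssim r_*:=C_5\theta$, with $C_5$ large, and likewise for $s'$. By symmetry assume $r\le r'$.

**The $L^2$ bound.** The phase $\varphi$ is nondegenerate in $(X;\omega,\sigma)$. So the operator $F$ with kernel $h^{-n/2}e^{i\varphi/h}a'$ is bounded on $L^2$. Factoring through $F$ and applying Cauchy–Schwarz in $\sigma,\sigma'$ bounds each piece of $T_N$ by $\theta(rr')^{1/2}$. After summing in $N$,
$$N_2=(rr')^{1/2}.\tag{7.2}$$

**The kernel.** Localize $z$ and $z'$ to small fixed sets. By (5.3), either the $\eta$-integral is $O(h^\infty)$ or stationary phase applies. In the latter case, let $\Gamma(E,x\sigma,x'\sigma')$ be the critical value in $\eta$ of
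$$\psi(X,\omega)-\psi(X',\omega)+x\sigma\,m(X,\omega)-x'\sigma'm(X',\omega).$$
It is smooth in its arguments and in $X,X'$, and $|\Gamma_E|\approx1$. Write $\Gamma=\Gamma|_{E=0}+E\Gamma_1$ and $k(E)=K\mathsf k(e)$, so that $\mathsf k$ is $C^\infty$-close to $\frac2{3\pi}e^{3/2}$. The part of the phase that depends on $e$ is
$$\frac{\theta^2}h\big[e\Gamma_1-\theta(s-s')e-2\pi N\theta\,\mathsf k(e)\big].$$
Critical points occur only when $|N|\theta\approx1$, and they are nondegenerate. Their values $e_N$ at $s=s'=0$ are separated by $\gtrsim\theta$.

Stationary phase in $\eta$ and $e$ gives, up to $O(h^\infty)$,
$$|T_N(X,X')|\lesssim h^{-\frac{n-1}2}K|J_N|,\qquad J_N=\iint e^{iK\Psi}\mathfrak b\,ds\,ds'.$$
Here $\mathfrak b$ is a uniformly smooth function times the dyadic cutoffs. The critical value of the bracket above is a smooth function of $\theta(s-s')$, $\theta^3\bar xs$ and $\theta^3\bar x's'$, with nonzero second derivative in the first argument. Taylor expansion therefore gives
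$$\Psi=\frac{s^3-s'^3}3-A_Ns+A_N's'+c\,\theta(s-s')^2+\theta^2\Psi_3+\theta^3\Psi_2.\tag{7.3}$$
Here $|c|\approx1$, and $\Psi_i$ vanishes to order $i$ at $s=s'=0$. The functions $c,\Psi_2,\Psi_3$ are uniformly smooth, also in $z,z',\bar x,\bar x'$. Up to $O(\theta^2)$, the differences $A_N-e_N$ and $A_N'-e_N$ are independent of $N$.

We have $\Psi_s=s^2-A_N+O(\theta)$ and $K\theta^2\ge h^{-1/6}$. Integration by parts in $s$ shows that only $O(1+r^2/\theta)$ values of $N$ contribute more than $O(h^\infty)$.

**Case 1: $r'>r_*$.** Here $|\Psi_{s's'}|\approx r'$ and $Kr'^3\ge1$. Stationary phase in $s'$ gives a factor $(Kr')^{-1/2}$. The critical point has $s$-derivative $O(\theta/r')$. So the reduced phase has second derivative $2s+O(\theta)$ and third derivative close to 2.

If $r>r_*$, van der Corput's second derivative test gives $N_\infty=(1+r^2/\theta)(rr')^{-1/2}$. By (7.1) and (7.2), these pieces contribute
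$$\sum_{r_*<r\le r'}\big(h^{1/6}(1+r^2/\theta)(rr')^{-1/12}\big)^\vartheta\lesssim(h^{1/6}/\theta)^\vartheta.$$

If $r=r_*$, the third derivative test gives $N_\infty=K^{1/6}r'^{-1/2}\le h^{-1/6}$. These pieces contribute $O(\theta^{5\vartheta/12})$.

**Case 2: $r=r'=r_*$.** Put $(s,s')=\theta(S,S')$ and $\Lambda=K\theta^3=\theta^6/h\ge1$. Then $K|J_N|=\theta^{-1}\Lambda|\tilde J|$, where $\tilde J$ is an integral over a bounded square with phase $\Lambda\tilde\Psi$, and
$$\tilde\Psi=\frac{S^3-S'^3}3+c(S-S')^2+\text{linear terms}+O_{C^\infty}(\theta^2).$$
Set
$$\Delta=\tfrac14\det\tilde\Psi''=c(S-S')-SS'+O_{C^\infty}(\theta^2).$$
This function is uniformly smooth in $(z,\bar x,z',\bar x',S,S')$. Its gradient in $(S,S')$ does not vanish near its zero set. With $\varrho=\Lambda^{-1/4}$, split the amplitude of $T_N$ using $\phi(\Delta/\varrho)$ and $1-\phi(\Delta/\varrho)$. Call the parts *singular* and *regular*. We claim that
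$$|\tilde J_{\rm reg}|\lesssim\Lambda^{-1}\varrho^{-1/2},\qquad|\tilde J_{\rm sing}|\lesssim\Lambda^{-3/4}.\tag{7.4}$$

Consider first the phase without its $O(\theta^2)$ error. Its Hessian always has rank at least one. Where $\Delta=0$, the kernel is spanned by $(c,S+c)$, and the third derivative in that direction is $2(c^3-(S+c)^3)$. On $\{\Delta=0\}$ this vanishes only at the origin. There, write $S=u+w$ and $S'=u-w$. Eliminating $w$ from the nonlinear part gives $-u^4/(4c)+O(u^5)$.

These conditions are stable under the error. So locally, unless the phase is nonstationary or nondegenerate, stationary phase in one variable gives $\Lambda^{-1/2}$ times an integral with a phase $\Psi_1(u)$ that has these properties:

- $|\Psi_1''|\approx|\Delta|$;
- either $\Psi_1'''$ or $\Psi_1''''$ is bounded away from zero;
- $\Delta$ has at most two intervals of monotonicity in $u$.

The cutoff contributes a stationary phase remainder $O(\Lambda^{-3/2}\varrho^{-2})=O(\Lambda^{-1})$. Van der Corput's lemma now bounds the whole integral by $\Lambda^{-3/4}$, and its regular part by $\Lambda^{-1}\varrho^{-1/2}$. This proves (7.4).

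The singular part contains the swallowtails, and its kernel bound alone is insufficient. The following gain compensates.

**Lemma 8.** *The singular part of $T_N$ has $L^2$ norm $O(\theta^2\varrho^{1/2})$.*

*Proof.* Partition each of the variables $z,\bar x,z',\bar x',e,\eta,S,S'$ smoothly at scale $\varrho$. On each cell expand $\phi(\Delta/\varrho)$ in a Fourier series. The coefficients decay rapidly and uniformly, so we may fix one Fourier mode. The cutoffs on each cell are then products of functions of one variable.

A cell determines a cell $\mathfrak c$ in $(X,\omega,\sigma)$ and a cell $\mathfrak c'$ in $(X',\omega,\sigma')$. Its $\sigma$ and $\sigma'$ intervals have length $\theta^2\varrho$. So its contribution to $\langle T_Nf,g\rangle$ is
$$O\big(\theta^2\varrho\,\|g_{\mathfrak c}\|\,\|f_{\mathfrak c'}\|\big).$$
Here $g_{\mathfrak c}$ is obtained by multiplying $g$ by the modulated $X$-cutoff, applying $F^*$, and restricting to the $(\omega,\sigma)$-cell. Thus $\sum\|g_{\mathfrak c}\|^2\lesssim\|g\|^2$, and likewise for $f$.

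Write $\varphi'=\varphi(X',\omega,\sigma')$. A cell contributes $O(h^\infty)$ unless
$$\varphi_\omega-\varphi'_\omega-2\pi hN\nabla_\omega k,\qquad\theta^{-2}\varphi_\sigma,\qquad\theta^{-2}\varphi'_{\sigma'}$$
are all $O(\varrho)$ on it. Indeed, these functions are uniformly smooth in the rescaled variables. If one of them is larger, each integration by parts gains a factor of at least $\theta^4\varrho^2/h=\theta h^{-1/2}\ge h^{-1/3}$.

Group the remaining cells by the value of $(e,\eta,\varphi_\omega)$ to accuracy $\varrho$. Each $\mathfrak c$ and each $\mathfrak c'$ occurs in $O(1)$ groups. In the rescaled variables,
$$\varphi_\omega=\psi_\omega(0,z,\omega)+O_{C^1}(\theta^2),\qquad\theta^{-2}\varphi_\sigma=\bar xm-e+\theta^2S^2.$$
So, within a group, $(z,\bar x)$ is determined up to $O(\varrho)$ by a function of $S$ with derivative $O(\theta^2)$. The same holds for $(z',\bar x')$ and $S'$.

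The condition $|\Delta|\lesssim\varrho$ therefore confines $(S,S')$ to an $O(\varrho)$-neighborhood of a regular curve. Hence each group has $O(1/\varrho)$ cells. Cauchy–Schwarz within each group, and then over the groups, gives the norm $O(\theta^2\varrho\cdot\varrho^{-1/2})$. ∎

There are $O(1/\theta)$ values of $N$ in all, and $O(1)$ of them contribute to the kernel at a given point. The two parts therefore have
$$(N_\infty,N_2)=(\theta^{-1}\Lambda^{1/8},\ \theta)\quad\text{(regular)},\qquad(N_\infty,N_2)=(\theta^{-1}\Lambda^{1/4},\ \theta\Lambda^{-1/8})\quad\text{(singular)}.$$
Now $h^{1/6}=\theta\Lambda^{-1/6}$, and both $\frac18$ and $\frac14-\frac5{48}=\frac7{48}$ are less than $\frac16$. By (7.1), each part contributes $O(\theta^{5\vartheta/6})$.

Altogether, the dyadic term with parameter $\theta$ has
$$[\![\,\cdot\,]\!]\lesssim(h^{1/6}/\theta)^\vartheta+\theta^{5\vartheta/12}.$$
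The sum over $h^{1/6}\le\theta\le1$ is bounded uniformly in $h$. With §6, this proves (5.9), hence Proposition 6 and Theorem 1. ∎
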